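\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\Rk}{\medskip\noindent{\em Remark} }

\title{Controlled Geometry via Approximate Comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Perelman's stability theorem does not need a curvature bound. It holds, with bi-H\"older homeomorphisms, for length spaces which on every scale are close to noncollapsed Alexandrov spaces. If the error in triangle comparison is summable over the scales, the homeomorphisms are uniformly bi-Lipschitz. As applications, bi-Lipschitz stability and finiteness, and Gromov's Betti number estimate, are extended to $L^p$ lower bounds on sectional curvature for every $p>n/2$.
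\end{abstract}

\section{Introduction}

Finiteness theorems in Riemannian geometry rest on a uniform description of small balls, and there are two classical ways to obtain one. The first compares the balls with Euclidean space. This is what the norms of Petersen, Wei and Ye \cite{PWY} measure, and the question behind their work is how weak local control can be and still govern topology. The Reifenberg condition of Cheeger and Colding \cite{CC2} is a very weak control of this kind. It tolerates a small error on every scale, but no sharp singularity.

The second way is a lower bound on sectional curvature. It gives the finiteness theorem of Grove, Petersen and Wu \cite{GPW}, Perelman's stability theorem \cite{P1,K2} and Gromov's Betti number estimate \cite{G}. It tolerates sharp singularities, but no error.

In this paper we show that singularities and errors can be admitted together. We measure the error in two ways. One is the distance from a ball to the class of Alexandrov spaces. The other is a one-sided norm. For a complete length space $X$, let $\|X\|_r$ be the least $q\ge0$ such that
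\begin{equation}\label{norm}
\sum_{1\le i<j\le3}t_it_j|x_ix_j|^2\le\sum_{i=1}^3t_i|xx_i|^2+q^2r^2
\end{equation}
for all $x\in X$, all $x_1,x_2,x_3\in B(x,r)$ and all weights $t_i\ge0$ of sum $1$. With $q=0$ this is Sturm's characterization of nonnegative curvature \cite{St}. A {\em $\delta$-approximation} is a map which changes distances by at most $\delta$ and has $\delta$-dense image. An approximation between balls is required to preserve centers.

\medskip\noindent{\bf Definition}. Let $n\ge2$ and $v,\delta>0$. Let $\cA(n,v)$ be the class of pointed complete $n$-dimensional Alexandrov spaces $(Y,y)$ with curvature $\ge-1$ and $\vol B(y,1)\ge v$.

A complete length space belongs to $\cR(n,v,\delta)$ if each of its balls of radius $r\le1$, rescaled by $1/r$, is the target of a $\delta$-approximation from $B(y,1)$ for some $(Y,y)\in\cA(n,v)$.

Let $Q:(0,1]\to[0,\infty)$ be nondecreasing with $\int_0^1Q(r)\,dr/r<\infty$. A complete length space $X$ belongs to $\cM(n,v,Q)$ if it carries a Borel measure $\nu$ such that, for all $x$ and all $r\le1$,
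\[
vr^n\le\nu(B(x,r))\le v^{-1}r^n,\qquad\|X\|_r\le Q(r).
\]

\Rk 1. The models $Y$ need not be manifolds, and they may change with the point and the scale.

\Rk 2. The norm is bounded by a power of $r$ on Alexandrov spaces, under the weak $C^{0,\alpha}$ bounds of \cite{PWY}, and under $L^p$ lower bounds on sectional curvature. See \S2.

\begin{theo}\label{A}
Given $n,v,\eps$ and $0<\alpha<1$, there are $\delta>0$ and $C$ with the following properties. Every space in $\cR(n,v,\delta)$ is locally $\alpha$-bi-H\"older homeomorphic to open subsets of $n$-dimensional Alexandrov spaces. Every $\delta$-approximation between two spaces in $\cR(n,v,\delta)$ is $\eps$-close to a homeomorphism $h$ with
\[
C^{-1}|xy|^{1/\alpha}\le|h(x)h(y)|\le C|xy|^\alpha\qquad(|xy|\le1).
\]
In particular, the members of diameter $\le D$ fall into finitely many homeomorphism types.
\end{theo}

\begin{theo}\label{B}
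There is $L=L(n,v,Q)$ such that, for $0<\delta\le1/L$, every $\delta$-approximation between two spaces in $\cM(n,v,Q)$ is $L\delta$-close to an $L$-bi-Lipschitz homeomorphism.
\end{theo}

When all the models are Euclidean, Theorem~\ref{A} is the intrinsic Reifenberg theorem \cite[Appendix 1]{CC2}. When the spaces themselves are Alexandrov spaces, it contains Perelman's theorem. A Reifenberg theorem with singular models was proved by David, De Pauw and Toro \cite{DDT} for subsets of $\R^3$, the models being the three minimal cones. For Alexandrov spaces, Perelman announced that his homeomorphisms can be made bi-Lipschitz. Lipschitz homotopy equivalences were obtained in \cite{FMY}, and the announced statement was proved in a recent preprint of Lebedeva \cite{L}. We use her theorem, stated below as Theorem~\ref{leb}, to compare models with each other. Theorem~\ref{B} extends it to spaces with no curvature bound.

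We give two applications. On a Riemannian manifold let $K_-(x)\ge0$ be the negative part of the smallest sectional curvature at $x$, and let $\avg$ denote the mean value.

\begin{theo}[Stability and finiteness]\label{C}
Let $p>n/2$. The conclusion of Theorem~\ref{B} holds, with $L=L(n,p,\Lambda,v)$, for the complete Riemannian $n$-manifolds satisfying
\[
\int_{B(x,1)}K_-^p\le\Lambda,\qquad\vol B(x,r)\ge vr^n\qquad(x\in M,\ r\le1),
\]
and for their Gromov-Hausdorff limits. Each of these spaces of diameter $\le D$ is $L$-bi-Lipschitz homeomorphic to one of finitely many smooth closed Riemannian manifolds.
\end{theo}

\begin{theo}[Betti number estimate]\label{D}
For $p>n/2$ there are $\eps(n,p)>0$ and $C(n,p)$ such that a closed Riemannian $n$-manifold with $\avg_{B(x,1)}K_-^p\le\eps$ for all $x$ satisfies, over any field,
\[
\sum_ib_i(M)\le C^{1+\diam M}.
\]
\end{theo}

Thus the metrics in Theorem~\ref{C} can be smoothed, up to a uniformly bi-Lipschitz homeomorphism, although their curvature has no upper bound of any kind. Theorem~\ref{D} allows collapse and does not depend on \cite{L}. Both theorems fail for $p<n/2$, as one sees by attaching many tiny handles to a flat torus. Two-sided integral bounds were treated by Yang \cite{Y}. For one-sided bounds, Petersen, Shteingold and Wei \cite{PSW} obtained versions of Cheeger's lemma and of the Grove-Petersen finiteness theorem from a volume estimate for tubes, which needs $p>n-1$.

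The proof of Theorem~\ref{A} follows the plan of \cite{CC2}. On each scale we assemble the models into one space, and then we compare consecutive scales. Since there are no partitions of unity for maps into singular spaces, we patch by the deformation theory of Siebenmann \cite{Si} and Sullivan \cite{Su}; see also \cite{SS,TV,Al}.

In the Euclidean case, a Lipschitz version follows by multiplying distortions close to $1$. This cannot work here, because rounding off a cone point costs a definite factor, however small the error is. Instead we show that the cost need not be paid as long as the space resembles one fixed cone. Directions to distant points identify the copies of this cone on different scales. Where the resemblance ends, only less singular cones occur, and an extremal choice of the cone disposes of them. The stopping argument is in the spirit of the decompositions of Li and Naber \cite{LN}.

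\section{Norm, Comparison and Curvature}

We use the basic theory of Alexandrov spaces \cite{BGP} freely. The spaces in our classes are locally doubling ($\delta$ being small), hence proper and precompact in the pointed Gromov-Hausdorff topology. We write $\lambda X$ for $X$ with distances multiplied by $\lambda$.

Let $m$ lie on a shortest path from $x$ to $y$, with $|xm|=\mu|xy|$, and let $x,y,z$ be within distance $r$ of $m$. Put
\[
A=(1-\mu)|zx|^2+\mu|zy|^2-\mu(1-\mu)|xy|^2\le4r^2.
\]
With center $m$ and weights $(1-s)(1-\mu)$, $(1-s)\mu$, $s$, inequality (\ref{norm}) reads $s(1-s)A\le s|zm|^2+\|X\|_r^2r^2$. Optimizing in $s$ gives
\begin{equation}\label{side}
|zm|^2\ge A-4\|X\|_rr^2.
\end{equation}
In particular, a space whose norm vanishes on all scales has nonnegative curvature. Note also that (\ref{norm}) and the bounds on $\nu$ pass to limits. So the pointed class $\cM(n,v,Q)$ is compact. It is preserved by $X\mapsto\lambda X$ for $\lambda\ge1$.

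\begin{lem}\label{mono}
Suppose $\|X\|_r\le Q(r)$ for $r\le1$, and put $\omega(r)=\int_0^rQ(s)\,ds/s$. Let $\gamma,\gamma':[0,1]\to X$ be constant speed shortest paths from one point, of lengths at most $\ell\le1/4$. Then for $0<\mu\le1$,
\[
\mu^{-2}|\gamma(\mu)\gamma'(\mu)|^2\ge|\gamma(1)\gamma'(1)|^2-200\,\ell^2\omega(4\ell).
\]
\end{lem}
\begin{proof}
Let $a,b$ be the lengths, $d=|\gamma(1)\gamma'(1)|$ and $E=16\ell^2Q(2\ell)$. Two applications of (\ref{side}) give
\begin{align*}
|\gamma(\mu)\gamma'(1)|^2&\ge(1-\mu)b^2+\mu d^2-\mu(1-\mu)a^2-E,\\
|\gamma(\mu)\gamma'(\mu)|^2&\ge(1-\mu)\mu^2a^2+\mu|\gamma(\mu)\gamma'(1)|^2-\mu(1-\mu)b^2-E\ge\mu^2d^2-2E.
\end{align*}
For $\mu\ge1/2$ the loss is therefore at most $128\ell^2Q(2\ell)$. Iterate, and use $\sum_{j\ge0}Q(2^{1-j}\ell)\le\omega(4\ell)/\log2$.
\end{proof}

Curvature conditions bound the norm as follows.

\begin{prop}\label{curv}
Let $r\le1$.

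a) If $X$ is an Alexandrov space of curvature $\ge-1$, then $\|X\|_r\le Cr$.

b) If $M^n$ is complete, $p>n/2$ and $\avg_{B(x,1)}K_-^p\le\eps(n,p)$ for all $x$, then $\|M\|_r\le C(n,p)r^\beta$, where $\beta=(1-\frac n{2p})/(6n+2)$.

c) If $M^n$ is complete, $\Ric\ge-(n-1)$ and $r\le1/20$, then
\[
\|M\|_r\le C(n)\sup_x\left(r^2\avg_{B(x,20r)}K_-\right)^{1/(6n+2)}.
\]
\end{prop}
\begin{proof}
Any three directions at a point of an Alexandrov space embed isometrically in $S^2$. So a) follows from hinge comparison and (\ref{norm}) in $\R^3$.

In case b), Petersen and Wei \cite{PW1,PW2} proved that
\begin{equation}\label{doub}
\vol B(x,s)\ge\tfrac12(s/r)^n\vol B(x,r)\qquad(s\le r\le1)
\end{equation}
if $\eps(n,p)$ is small. In case c) the same holds with another constant by Bishop-Gromov.

We first adapt their Laplacian estimate to the Hessian. Off the cut locus of $x$, let $\phi=\phi_x$ be the positive part of $\lambda-1/t$, where $t=|x\,\cdot\,|$ and $\lambda$ is the largest principal curvature of the distance sphere. On the cut locus put $\phi_x=\infty$. If $J$ is the volume density in polar coordinates, the Riccati equation gives, almost everywhere on each radial geodesic before the cut point,
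\[
\phi'+\phi^2+2\phi/t\le K_-,\qquad\phi(0)=0,\qquad J'/J\le(n-1)(1/t+\phi).
\]
Hence $\phi_x(z)\le\int_{[xz]}K_-$. Also, for $p>n/2$,
\[
(\phi^{2p-1}J)'\le\left((2p-1)K_-\phi^{2p-2}-(2p-n)\phi^{2p}\right)J.
\]
Integration and H\"older's inequality give $\int_{B(x,R)}\phi_x^{2p}\le C\int_{B(x,R)}K_-^p$.

Rescale so that $r=1$, fix a ball $B=B(x_0,2)$, and put
\[
k=(\vol B)^{-2}\int_B\int_{B(x,6)}\phi_x(z)\,dz\,dx.
\]
In terms of the original metric, $k\le Cr^{1-n/2p}$ in case b), where we may assume $r\le1/20$. In case c) the segment inequality \cite[Theorem 2.11]{CC1} gives $k\le Cr^2\avg_{B(x_0,20r)}K_-$. It remains to prove (\ref{norm}) at $x_0$ with $q^2\le Ck^{1/(3n+1)}$.

Let $x,y,z\in B$, with $y,z$ outside the cut locus of $x$, and let $\gamma_{xy}:[0,1]\to B(z,6)$ be the shortest path from $x$ to $y$. The function $|z\gamma_{xy}(s)|^2$ is semiconcave, with second derivative at most $2|xy|^2(1+6\phi_z)$. Therefore
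\begin{equation}\label{hinge}
|yz|^2\le|\log_xy-\log_xz|^2+C\int_0^1\phi_z(\gamma_{xy}(s))\,ds.
\end{equation}

Put $w=J/t^{n-1}$ along $\gamma_{xy}$ and $\ell=|xy|$. Call $(x,y)$ regular if $w\ge w(\ell)/2$ on $[\ell/2,\ell]$, and the same holds with $x$ and $y$ exchanged. If the first condition fails, then $w'\le(n-1)\phi w$ gives $J(\ell)\le C\int_0^\ell\phi J\,dt$. So the irregular pairs have measure at most $Ck(\vol B)^2$.

On regular pairs, for $s\ge1/2$, the map $y\mapsto\gamma_{xy}(s)$ is injective with Jacobian at least $2^{-n-1}$. For $s\le1/2$ the same is true of $x\mapsto\gamma_{xy}(s)$. So the last term of (\ref{hinge}), integrated over regular pairs and $z\in B$, is at most $Ck(\vol B)^3$. Consequently, for $\sigma\le1$, it exceeds $\sigma$ only on a set of triples of measure at most $Ck\sigma^{-1}(\vol B)^3$.

Take $\sigma=C'k^{1/(3n+1)}$ with $C'$ large; if $\sigma>1$ there is nothing to prove. By (\ref{doub}), the exceptional set has less than a third of the measure of any product of three $\sigma$-balls centered in $B(x_0,1)$. Given $x_1,x_2,x_3\in B(x_0,1)$, we can therefore move each of the four points by at most $\sigma$ so that the three hinges at $x_0$ satisfy (\ref{hinge}) with error at most $\sigma$. Since (\ref{norm}) holds in the tangent space with $q=0$, it holds for the original points with $q^2=C\sigma$.
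\end{proof}

Likewise, in a chart with a $C^{0,\alpha}$ bound the metric is constant on $r$-balls up to a factor $1+Cr^\alpha$. Lifting the three shortest paths shows that a weak $C^{0,\alpha}$ bound gives $\|M\|_r\le Cr^{\alpha/2}$.

\section{Patching I}

From now on {\em embedding} means open embedding. Let $h$ embed a ball $B(x,r)$ of a proper space in a length space, and let $a<r$. Since balls in the target are connected,
\begin{equation}\label{ball}
|h(x)h(x')|\ge b\ \text{ whenever }|xx'|=a\quad\Longrightarrow\quad h(B(x,a))\supset B(h(x),b).
\end{equation}
In particular, limits of $L$-bi-Lipschitz embeddings are embeddings.

\begin{theo}[Lebedeva \cite{L}]\label{leb}
If compact $n$-dimensional Alexandrov spaces $Y_i$ of curvature $\ge-1$ converge to a compact $n$-dimensional space $Y$, then there is $L$ such that $Y_i$ is $L$-bi-Lipschitz homeomorphic to $Y$ for all large $i$.
\end{theo}

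Call a pointed convergent sequence $X_i\to Y$ {\em trivial near} a compact set $K\subset Y$ if $K$ has a neighborhood $U$ with the following property. Every subsequence has a further subsequence admitting uniformly bi-Lipschitz embeddings $U\to X_i$ which converge to the inclusion.

\begin{lem}\label{loc}
A noncollapsing sequence $Y_i\to Y$ of $n$-dimensional Alexandrov spaces of curvature $\ge-1$ is trivial near each point $y$. In particular, every point of an Alexandrov space has a neighborhood bi-Lipschitz homeomorphic to an open subset of its tangent cone.
\end{lem}
\begin{proof}
On a ball about $y$ there is a strictly concave function $f$, with its maximum at $y$, which is the uniform limit of concave functions $f_i$ on the corresponding balls of $Y_i$ (\cite[3.6]{P2}, \cite[\S4]{K1}; see also \cite[\S3]{FMY}). For $c$ slightly below $f(y)$, the sets $C_i=\{f_i\ge c\}$ are compact and convex, contain balls of fixed radius converging to a ball about $y$, and converge to $C=\{f\ge c\}$. Theorem~\ref{leb} gives uniformly bi-Lipschitz homeomorphisms $g_i:C\to C_i$. They subconverge to a bi-Lipschitz homeomorphism $g$ of $C$, and $g_ig^{-1}$ converges to the identity. For the last assertion, take $\lambda Y\to T_yY$.
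\end{proof}

Our substitute for partitions of unity is the next proposition, which is proved at the end of this section. It will be essential in \S5 that the closeness required of $h$ does not depend on its Lipschitz constant.

\begin{prop}\label{def}
Let $Y$ be an Alexandrov space, $U\subset Y$ open and $K\subset U$ compact. To every locally bi-Lipschitz embedding $h:U\to Y$ uniformly close enough to the inclusion one can assign a homeomorphism $\hat h$ of $Y$, compactly supported in $U$, with $\hat h=h$ on $K$. Moreover $\hat h\to id$ uniformly as $h\to id$ uniformly, and if $h$ is locally $L$-bi-Lipschitz then $\hat h$ is $L'(L,Y,U,K)$-bi-Lipschitz.
\end{prop}

Call a family $\cB$ of balls in proper length spaces {\em tame} if, after rescaling to radius $1$, they admit uniformly bi-Lipschitz embeddings into finitely many fixed balls of $n$-dimensional Alexandrov spaces. We refer to these embeddings as charts. For a ball $B$, the concentric ball with $c$ times the radius is $cB$.

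\begin{lem}\label{patch}
Let $\cB$ be tame. For every $\eps>0$ there is $\delta>0$, and for every $L$ there is $L'$, with the following property. Let $Z$ be a proper length space, $\rho:Z\to[0,\infty)$ a $1$-Lipschitz function, and $\Omega\subset\{\rho>0\}$. For $z\in\Omega$ suppose that $B_z=B(z,\rho(z)/2)$ belongs to $\cB$, and let $h_z$ embed $B_z$ in a space $N$. Suppose that each $h_z^{-1}h_{z'}$ is defined on $\frac12B_z\cap\frac12B_{z'}$, where it is locally $L$-bi-Lipschitz and $\delta\rho(z)$-close to the identity.

Then there is a map $h:\bigcup_z\frac1{100}B_z\to N$ such that each $h_z^{-1}h$ is an embedding of $\frac1{100}B_z$, locally $L'$-bi-Lipschitz and $\eps\rho(z)$-close to the identity. Here $\delta$ does not depend on $L$, nor $L'$ on $\eps$.
\end{lem}
\begin{proof}
For fixed $\sigma$, Proposition~\ref{def} holds uniformly for all compact $K\subset\frac12B_z$ and $U=B(K,\sigma\rho(z))$. Indeed, by (\ref{ball}), in a chart we can enlarge $K$ and shrink $U$ to a pair from a fixed finite list.

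Choose a maximal set of points $z_a\in\Omega$ such that the balls $B(z_a,\rho_a/500)$ are disjoint, where $\rho_a=\rho(z_a)$. Each $\frac1{100}B_z$ lies in some $V_a=B(z_a,\rho_a/100)$. By tameness we can color the indices with a bounded number $J$ of colors so that balls $B(z_a,\rho_a/10)$ of the same color are disjoint. Put $\sigma_j=100^{-j}$, and let $U_j(\sigma)$ be the union of the pieces $B(V_a,\sigma\rho_a)$ of colors $\le j$. We construct $h^j:U_j(\sigma_j)\to N$ such that for each $z\in\Omega$ the map $h_z^{-1}h^j$ is an embedding of $U_j(\sigma_j)\cap B(z,\rho(z)/5)$, locally $L_j$-bi-Lipschitz and $\eps_j\rho(z)$-close to the identity.

Let $a$ have color $j+1$, and put $K=\overline{U_j(\sigma_j/2)}\cap\bar B(z_a,\rho_a/10)$. The embedding $u=h_{z_a}^{-1}h^j$ is defined on $B(K,\sigma_j\rho_a/4)$, so we obtain $\hat u$. (If $K$ is empty, take the identity.) Set $h^{j+1}=h_{z_a}\hat u$ on the piece of $a$, and $h^{j+1}=h^j$ on the older pieces. These definitions agree on overlaps, and $h^{j+1}=h_{z_a}\hat u$ on all of $U_{j+1}(\sigma_{j+1})\cap B(z_a,\rho_a/10)$.

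The estimates for $h_z^{-1}h^{j+1}$ follow from those for $\hat u$ and $h_z^{-1}h_{z_a}$. Two points with the same image under this map are very close. So either both lie in older pieces, or both lie in one of the balls $B(z_a,\rho_a/10)$ just considered. In either case they coincide. Finally, $\eps_J\to0$ as $\delta\to0$, and $L_J$ is bounded in terms of $L$.
\end{proof}

We shall mostly use the following case. Suppose that $N$ is a length space, and that each $h_z$ is $L$-bi-Lipschitz and $\delta\rho(z)$-close to one map $\Psi$ which changes distances in $B_z$ by at most $\delta\rho(z)$. By (\ref{ball}) the hypothesis then holds with $6\delta$ and $L^2$. For small $\delta$ the map $h$ is $2\eps\rho(z)$-close to $\Psi$ on $\frac1{100}B_z$. It is uniformly bi-Lipschitz on $B(z,\rho(z)/1000)$, because shortest paths stay in $\frac1{100}B_z$ and in its image.

\begin{lem}\label{near}
Let $\cB$ be tame. There is $L$ such that for every $\eps>0$ and some $\delta>0$, every $\delta r$-approximation $B\to B'$ between members of $\cB$ of radius $r$ is $\eps r$-close on $\frac12B$ to an $L$-bi-Lipschitz embedding.
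\end{lem}
\begin{proof}
Let the charts be $\Lambda$-bi-Lipschitz, and consider $\delta_i$-approximations $B_i\to B_i'$ with $r=1$ and $\delta_i\to0$. They identify the limits of $B_i$ and $B_i'$ along a subsequence. The charts $\chi_i,\chi_i'$ subconverge to embeddings $\chi,\chi'$ of this limit. By (\ref{ball}), $(\chi_i')^{-1}\chi'\chi^{-1}\chi_i$ is defined on $\frac12B_i$ for large $i$. It is $\Lambda^4$-bi-Lipschitz, and its distance from the given approximation tends to $0$.
\end{proof}

\begin{coro}\label{tame}
a) If proper length spaces $X_i$ converge to an $n$-dimensional Alexandrov space, and the sequence is trivial near each point of a compact set $K$, then it is trivial near $K$.

b) The balls $B(y',r)$ with $|yy'|+r\le1$, for $(Y,y)\in\cA(n,v)$, form a tame family.
\end{coro}
\begin{proof}
For a), cover a compact neighborhood of $K$ by finitely many of the given neighborhoods, and apply Lemma~\ref{patch} with a small constant $\rho$.

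By a) and Lemma~\ref{loc}, each $(Y,y)\in\cA(n,v)$ has a neighborhood in $\cA(n,v)$ whose unit balls embed in $B(y,2)$ with a common bi-Lipschitz constant. Since $\cA(n,v)$ is compact, its unit balls form a tame family. By Bishop-Gromov, the balls in b) rescale to unit balls of some $\cA(n,v')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{def}]
We combine Siebenmann's induction over strata \cite{Si} with Sullivan's hyperbolic version of the torus trick \cite{Su,SS,TV}. All neighborhoods, supports and auxiliary maps below are chosen independently of $h$.

{\em Reduction to a handle.} Call a compact set $K$ flexible if the following holds for every open $U\supset K$ and closed $A$. For those $h$ which are the identity on a given neighborhood of $A$, the proposition is true with $\hat h=h$ near $K$ and with $\hat h$ supported in $U\setminus A$. Replacing $h$ by $\hat h^{-1}h$ then makes it the identity near $K\cup A$. We can continue with $K\cup A$ in place of $A$ and compose the resulting homeomorphisms. So finite unions of flexible sets are flexible.

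By Lemma~\ref{loc} it suffices to treat compact subsets of $\R^k\times C$, where $C$ is a cone of nonnegative curvature and dimension $\dim Y-k$, possibly a point. We use descending induction on $k$. By Lemma~\ref{loc} for the link of $C$, the complement of the axis $\R^k$ is locally bi-Lipschitz to spaces $\R^{k+1}\times C'$. So compact sets off the axis are flexible, and it remains to treat $K\subset\R^k$.

Cover $K$ by cubes of a grid so fine that they lie in $U$, and that $h=id$ near every face meeting $A$. Add these faces to $A$, and treat the other faces in order of increasing dimension. We are reduced to a $j$-cube $\sigma$ with $\sigma\cap A=\partial\sigma$.

Write the space as $\R^m\times E$, where $m=k-j$ and $\sigma$ is centered at the vertex of the cone $E=\R^j\times C$. Take a smaller concentric cube $\sigma'$ such that $h=id$ near the closure of $\sigma\setminus\sigma'$. Choose an open ball $B\subset\R^m$ and a closed ball $B_C\subset C$ about the origins, and $\lambda>1$, and put $G=\sigma'\times B_C$. If the balls are small and $\lambda$ is near $1$, then $\bar B\times\lambda G\subset U\setminus A$ and $h=id$ near $\bar B\times\partial\sigma'\times B_C$. The rest of $\bar B\times\partial G$ lies off the axis. After a correction supported off the axis, we may therefore assume that $h=id$ near $\bar B\times\partial G$.

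Let $g$ be $h$ on $B\times G$ and the identity on the rest of $B\times E$. We need a homeomorphism supported in $\bar B\times\lambda G$ which equals $g$ near $0\times E$. If $m=0$, take $g$ itself. Otherwise normalize $B$ to be the unit ball.

{\em Wrapping.} By \cite{Su} there is a closed hyperbolic $m$-manifold $S$ which is parallelizable after removal of a point $*$ (a circle if $m=1$). By \cite{H} there is an immersion $\iota:S\setminus*\to B$. Let $\pi:B\to S$ be the covering by the Poincar\'e ball, with $\pi(0)\ne*$. Composing $\iota$ with an embedding $\R^m\to B$, we arrange that $\iota\pi=id$ near $0$. Let $\Delta$ be a small closed coordinate ball about $*$, with $\pi(0)\notin\lambda\Delta$. Lift $g$ through $\iota\times id$ and extend by the identity outside $S\times G$. This gives an embedding $g_1$ of $(S\times E)\setminus(\Delta\times G)$ close to the inclusion.

{\em Filling.} Regard $D_a=\lambda^{a/6}(\Delta\times G)$, $a\le6$, as subsets of the cone $\R^m\times E$. Let $\mu$ be the dilation with $\mu D_a=D_{a-1}$. Fix a radial bi-Lipschitz homeomorphism $u$ which is the identity on $D_1$ and equals $\mu$ outside $D_4$. On $D_{11/2}$ put
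\[
\tau=(g_1ug_1^{-1})\circ(u^{-1}\mu),
\]
the first factor being extended by the identity over $D_{1/2}$. Then $\tau$ is close to $\mu$, it equals $\mu$ on $D_1$, and $\tau g_1=g_1\mu$ near $\partial D_5$. If $P$ is the compact region bounded by $g_1(\partial D_5)$, then $P\setminus\tau P=g_1(D_5\setminus D_4)$ and $\tau^5P\subset D_1$. Hence
\[
g_2(\mu^lx)=\tau^lg_1(x)\qquad(x\in D_5\setminus D_4,\ l\ge0)
\]
defines a homeomorphism $D_5\to P$ fixing the vertex. It commutes with $\mu$ on $D_0$, so only boundedly many iterates of $\tau$ enter its estimates. Thus it is close to the identity and has a controlled bi-Lipschitz constant. It extends by $g_1$ to a homeomorphism $g_2$ of $S\times E$ supported in $S\times\lambda G$.

{\em Unwrapping.} Lift $g_2$ through $\pi\times id$ to a homeomorphism $\tilde g$ of $B\times E$ which is close to the identity for the hyperbolic metric on $B$. It equals $g$ near $0\times E$. Put $\ell(y)=\min\{1,2(1-|y|)\}$ and $\kappa(y,e)=(y,\ell(y)e)$. Let $\hat h=\kappa\tilde g\kappa^{-1}$ on $B\times E$, and $\hat h=id$ elsewhere.

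On the product of the hyperbolic unit ball about $y$ with $2\lambda G$, the map $\kappa$ multiplies distances by $\ell(y)$, up to a fixed factor. So $\hat h$ is locally bi-Lipschitz on $B\times E$ with a controlled constant, and it moves $(y,e)$ by at most $o(1)\ell(y)$ as $h\to id$. It is therefore a homeomorphism. Cutting shortest paths at $\partial B\times E$ shows that it is bi-Lipschitz with the same constant.
\end{proof}

\section{Patching II}

In this section we assemble the models of a space $X\in\cR(n,v,\delta)$. A quantity is called bounded if it is bounded in terms of $n$ and $v$. We write $o(1)$ for a quantity which tends to $0$ with $\delta$, uniformly in the space and the scale, and $\phi\approx\psi$ for maps which are $o(1)$-close.

Fix a scale $r\le1/100$, and rescale so that $r=1$. Let $\{x_a\}$ be a maximal $1$-separated subset of $X$. For each $a$ choose a rescaled model $(Y_a,y_a)$ and an $o(1)$-approximation $\psi_a:B_a(100)\to B(x_a,100)$, where $B_a(t)=B(y_a,t)$. If $|x_ax_b|\le20$, then Lemma~\ref{near} and Corollary~\ref{tame} give an embedding
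\[
f_{ba}:B_a(30)\to Y_b,\qquad\psi_bf_{ba}\approx\psi_a,
\]
with bounded bi-Lipschitz constant. These maps satisfy the cocycle condition only approximately, and we have to correct them.

An {\em atlas of radius $t$} over a set $I$ of indices is a Hausdorff space $N$, covered by embeddings $\iota_a:B_a(t)\to N$ for $a\in I$, together with a map $\pi:N\to X$ such that\\
1) the transitions $\iota_b^{-1}\iota_a$ are locally bi-Lipschitz with bounded constants,\\
2) $\pi\iota_a\approx\psi_a$,\\
3) the image of $\iota_a$ contains $\pi^{-1}B(x_a,t-o(1))$.\\
Restricting all $\iota_a$ to radius $t'<t$ gives an atlas $N(t')$ of radius $t'$.

\begin{lem}\label{atlas}
If $\delta$ is small, there is an atlas of radius $4$ over the set of all indices.
\end{lem}
\begin{proof}
Color the indices with a bounded number $J$ of colors, so that points $x_a$ of the same color are more than $30$ apart. Put $\sigma=1/(3J)$. We start with the empty atlas of radius $5$ and add one color at a time, losing $3\sigma$ in radius.

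Let $N$ be an atlas of radius $t$ over the earlier colors $I$, and let $a$ have the next color. Put
\[
\Omega_a=\{z\in B_a(t):|\psi_a(z)x_b|\le t-\sigma\text{ for some }b\in I\}.
\]
For $z\in\Omega_a$ choose such a $b$, and let $h_z=\iota_bf_{ba}$ on $B(z,\sigma/2)$. Then $\pi h_z\approx\psi_a$. By 3) and (\ref{ball}), the image of $h_z$ contains $\pi^{-1}B(\psi_a(z),\sigma/3)$. So the maps $h_z^{-1}h_{z'}$ satisfy the hypothesis of Lemma~\ref{patch} with $\rho=\sigma$. We obtain a local homeomorphism
\[
g_a:B(\Omega_a,\sigma/400)\to N,\qquad\pi g_a\approx\psi_a,
\]
with bounded local bi-Lipschitz constants in the coordinates $\iota_b$. It is injective, because points with the same image are $o(1)$-close. By (\ref{ball}), its image contains $\pi^{-1}B(\psi_a(\Omega_a),\sigma/800)$.

Put $t'=t-3\sigma$. Attach $B_a(t')$ to $N(t')$ by identifying $z$ with $g_a(z)$ whenever both lie in these sets. The closure of the set of such $z$ lies in $\Omega_a$. So the graph of the identification is closed in $B_a(t')\times N(t')$, and the result is Hausdorff. Balls of the same color are attached along disjoint sets, so we can attach them all at once. On the new points put $\pi=\psi_a$.

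Properties 1) and 2) are clear. Property 3) holds for $b\in I$, because a point $z\in B_a(t')$ with $|\psi_a(z)x_b|<t'-o(1)$ lies in $\Omega_a$ and is identified with a point of $\iota_bB_b(t')$. It holds for $a$ by the above description of the image of $g_a$.
\end{proof}

Give $N$ the largest length metric for which all $\iota_a$ are locally $1$-Lipschitz. A path joining two points of $\iota_aB_a(2)$ either stays in $\iota_aB_a(4)$ or crosses the shell between these sets twice. So $\iota_a$ is bi-Lipschitz on $B_a(2)$ with a bounded constant $L_0$. By 3), the sets $\iota_aB_a(3/2)$ cover $N$. Subdividing paths in $N$ and in $X$, and undoing the rescaling, we find a bounded $C$ with
\begin{equation}\label{qi}
C^{-1}|zz'|-Cr\le|\pi(z)\pi(z')|\le C|zz'|+Cr\qquad(z,z'\in N).
\end{equation}
Thus $N$ is a connected proper length space, and $\pi(N)$ is $r$-dense in $X$. We call $(N,\pi)$ a {\em smoothing of $X$ on scale $r$}.

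\begin{lem}\label{comp}
There is a bounded $L_1$ such that the following holds for every $0<\lambda\le1$, if $\delta$ is small in terms of $n,v,\lambda$. Let $\Psi:X'\to X$ be a $\delta r$-approximation between members of $\cR(n,v,\delta)$. Let $N$ and $N'$ be their smoothings on scales $r$ and $\lambda r$, respectively for $X$ and $X'$. Then there is an $L_1$-bi-Lipschitz homeomorphism $h:N'\to N$ such that $\pi h$ is $\lambda r$-close to $\Psi\pi'$.
\end{lem}
\begin{proof}
Rescale so that $\lambda r=1$. For fixed $\lambda$, all errors in $N$ are still $o(1)$. Given $z\in N'$, choose $a$ with $z\in\iota_a'B_a'(3/2)$, and let $x_b$ be a net point of $X$ nearest to $\Psi(x_a')$. Lemma~\ref{near} gives an embedding $f:B_a'(30)\to Y_b$ with $\psi_bf\approx\Psi\psi_a'$. Its constant is bounded independently of $\lambda$, since Corollary~\ref{tame} covers arbitrarily small balls.

Put $\rho=1/(2L_0)$ and $h_z=\iota_bf(\iota_a')^{-1}$ on $B(z,\rho/2)$. These balls form a tame family. As in Lemma~\ref{atlas}, property 3) and (\ref{ball}) show that the maps $h_z^{-1}h_{z'}$ are defined where required and are $o(1)$-close to the identity. Lemma~\ref{patch} gives a local homeomorphism $h:N'\to N$ with $\pi h\approx\Psi\pi'$ and bounded local bi-Lipschitz constant. It is injective as before, and proper by (\ref{qi}). So it is a homeomorphism, and it is bi-Lipschitz because both spaces are length spaces.
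\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $r_0=\min\{\eps/10,1/100\}$, fix a small $\lambda<1/(2L_1)$, and put $r_j=\lambda^jr_0$. Let $(N_j,\pi_j)$ be a smoothing of $X$ on scale $r_j$. Lemma~\ref{comp} gives $L_1^j$-bi-Lipschitz homeomorphisms $h_j:N_0\to N_j$ such that $\pi_{j+1}h_{j+1}$ is $r_{j+1}$-close to $\pi_jh_j$. So $\pi_jh_j$ converges to a map $H:N_0\to X$, and is $r_j$-close to it. By (\ref{qi}), for every $j$,
\[
C^{-1}L_1^{-j}|zz'|-(C+2)r_j\le|H(z)H(z')|\le CL_1^j|zz'|+(C+2)r_j.
\]
Choose $j$ to balance the two terms on either side. For bounded $|zz'|$ this gives
\[
c\,|zz'|^{\log\lambda/\log(\lambda L_1)}\le|H(z)H(z')|\le c^{-1}|zz'|^{\log\lambda/\log(\lambda/L_1)}.
\]
Both exponents tend to $1$ as $\lambda\to0$, because $L_1$ does not depend on $\lambda$. The map $H$ is proper and has dense image, so it is a bi-H\"older homeomorphism. This proves the first assertion.

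For the second, construct $H':N_0'\to X'$ in the same way, and let $h:N_0'\to N_0$ be given by Lemma~\ref{comp} with $\lambda=1$. Then $Hh(H')^{-1}$ is $\eps$-close to the given approximation. Finiteness follows by precompactness.
\end{proof}

\section{Proof of Theorem 1.2}

We shall prove that the small balls of the spaces in $\cM=\cM(n,v,Q)$ form a tame family. A {\em blow-up sequence} is a pointed sequence $X_i=\lambda_i\tilde X_i$ with $\tilde X_i\in\cM$ and $\lambda_i\to\infty$. By \S2, its limits are $n$-dimensional Alexandrov spaces of nonnegative curvature, with $\vol B(w,r)\ge v'(n,v)r^n$ for all $w$ and $r$. By Corollary~\ref{tame}, all balls in all such limits form a tame family $\cB$.

Fix a metric for the pointed Gromov-Hausdorff topology. Call an $n$-dimensional cone $(T,o)$ of nonnegative curvature {\em stable} if there is $\Lambda$ with the following property. The balls $B(x,1/2)\subset\lambda X$, where $X\in\cM$, $\lambda\ge\Lambda$ and $(\lambda X,x)$ is $1/\Lambda$-close to $(T,o)$, form a tame family.

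If a blow-up sequence converges to $W$ and $T_wW$ is stable, then the sequence is trivial near $w$. Indeed, balls of a fixed small radius about points converging to $w$ have uniform charts $\chi_i$. These subconverge to some $\chi$, and we take $\chi_i^{-1}\chi$.

\begin{prop}\label{stable}
Every cone is stable.
\end{prop}

Suppose not. Stability is an open condition, and unstable cones are limits of blow-up sequences, so they form a compact set. Write $\Sigma\preceq\Sigma'$ if there is a noncontracting map $\Sigma\to\Sigma'$. This relation is closed, so by Zorn's lemma there is an unstable cone $T$ whose link $\Sigma$ is maximal. A noncontracting self-map of a compact space is a surjective isometry. Therefore
\begin{equation}\label{max}
\begin{array}{c}
\text{every noncontracting map from $\Sigma$ to the link}\\
\text{of an unstable cone is a surjective isometry.}
\end{array}
\end{equation}

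Write $T=\R^k\times T_0$, where the cone $T_0$ contains no line, and call $\R^k$ the axis. For $z\in T$ and $\xi\in\Sigma$ put $\langle z,\xi\rangle=|z|\cos\angle(z,\xi)$. For $\xi,\zeta\in\Sigma$ we write $|\xi-\zeta|$ for their distance in $T$. Choose a blow-up sequence $(X_i,o_i)\to(T,o)$ such that $B(o_i,1/2)$ has no $i$-bi-Lipschitz embedding in $B(o,1)$. We will construct such embeddings with a constant independent of $i$.

Let $R_i\to\infty$ so slowly that $R_i/\lambda_i\to0$ and that there are $o(1)$-approximations $B(o,2R_i)\to B(o_i,2R_i)$. Let $q_i(\xi)$ be the image of $R_i\xi$. By Lemma~\ref{mono}, unit speed shortest paths from a common point of $X_i$ satisfy
\begin{equation}\label{am}
\frac{|\gamma(t)\gamma'(t)|}t\ge\frac{|\gamma(t')\gamma'(t')|}{t'}-o(1)\qquad(0<t\le t'\le2R_i),
\end{equation}
uniformly as $i\to\infty$. This is the only use of the integrability of $Q$. If the paths start in $B(o_i,10)$ and end at $q_i(\xi)$ and $q_i(\zeta)$, the left side is at least $|\xi-\zeta|-o(1)$. For $x\in B(o_i,10)$ define
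\[
e_x:B(o,R_i/2)\to X_i
\]
by letting $e_x(t\xi)$ be the point at distance $t$ on a chosen shortest path from $x$ to $q_i(\xi)$.

Let $x_i\in B(o_i,10)$, let $s_i>0$ be bounded, and suppose that $(s_i^{-1}X_i,x_i)\to(W,w)$ along a subsequence. Along a nonprincipal ultrafilter on this subsequence, define $e:T\to W$ and $1$-Lipschitz functions $u_\xi$ on $W$ by
\[
e(z)=\lim e_{x_i}(s_iz),\qquad u_\xi=\lim s_i^{-1}\bigl(|\cdot q_i(\xi)|-|x_iq_i(\xi)|\bigr).
\]
By (\ref{am}) and comparison in $W$, the map $e$ is noncontracting. It takes rays from $o$ to rays from $w$.

\begin{lem}\label{rigid}
a) If $T_wW$ is unstable, then $e$ is a surjective isometry.

b) If $e$ is a surjective isometry, then the convergence to $e$ is uniform on bounded sets, and $u_\xi(e(z))=-\langle z,\xi\rangle$.
\end{lem}
\begin{proof}
a) The directions of the rays define a noncontracting map $\Sigma\to\Sigma_w$, which is a surjective isometry by (\ref{max}). By hinge comparison $e$ does not increase distances. It is onto, since every shortest path from $w$ starts in the direction of one of the rays.

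b) If $\xi_i\to\xi$, the chosen paths to $q_i(\xi_i)$ converge to a ray $e(t\xi')$. By (\ref{am}), $|\xi'-\zeta|\ge|\xi-\zeta|$ for all $\zeta$. So $\xi'=\xi$, which proves uniformity.

Since $u_\xi(e(t\xi))=-t$, we have $u_\xi(e(z))\le-\langle z,\xi\rangle$. Conversely, let $z=t\zeta$ and $\vartheta=\angle(\zeta,\xi)$. Shortest paths from $e_{x_i}(s_iz)$ to $q_i(\xi)$ converge to a ray $c$ from $e(z)$, along which $u_\xi$ decreases with unit speed. By (\ref{am}), $c$ makes an angle at least $\vartheta$ with the ray $e([t,\infty)\zeta)$. So it makes an angle at most $\pi-\vartheta$ with the segment back to $w$. By hinge comparison, as $\tau\to\infty$,
\[
0=u_\xi(w)\le u_\xi(c(\tau))+|w\,c(\tau)|\le u_\xi(e(z))+t\cos\vartheta+o(1).\qedhere
\]
\end{proof}

Given $\eta>0$, call a pair $(x,s)$ with $x\in B(o_i,10)$ and $s>0$ {\em good} if, for all $\eta s\le t<R_i/2$,\\
1) $|e_x(t\xi)e_x(t\zeta)|\le t(|\xi-\zeta|+\eta)$ for all $\xi,\zeta$,\\
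2) every point at distance $t$ from $x$ is within $\eta t$ of some $e_x(t\xi)$.\\
A good pair stays good when $s$ is increased. By (\ref{am}), for large $i$ it suffices to check 1) and 2) at the smallest $t$, with $\eta/2$ as the error. So Lemma~\ref{rigid} gives, for fixed $\eta$ and $c>0$,
\begin{equation}\label{good}
T_wW\text{ unstable}\quad\Longrightarrow\quad(x_i,cs_i)\text{ is good for almost all }i.
\end{equation}

Let $\xi_1,\dots,\xi_k$ be the standard basis of the axis. Define $F:X_i\to\R^k$ and the translated maps $E_x$ by
\[
F_j(x)=|o_iq_i(\xi_j)|-|xq_i(\xi_j)|,\qquad E_x(z)=e_x(z-F(x)).
\]
The next lemma says that these identifications with $T$ do not drift, however small the scale.

\begin{lem}\label{cons}
For every $\theta>0$ there is $\eta>0$ such that the following holds for large $i$. Let $(x,s)$ and $(x',s)$ be good, with $s\le100$ and $\min\{|xx'|,|F(x)-F(x')|\}\le10s$. Then $F(x')\in B(F(x),20s)$. On this ball $E_x$ is a $\theta s$-approximation to $B(x,20s)$, and $E_{x'}$ is $\theta s$-close to $E_x$.
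\end{lem}
\begin{proof}
Otherwise take counterexamples with $\eta\to0$ and $i\to\infty$. Assume first that $|xx'|/s$ is bounded, and rescale by $1/s$. By 1), 2) and hinge comparison, $e_x$ and $e_{x'}$ converge to surjective isometries $e,e':T\to W$. Put $g=e^{-1}e'$ and $a=g(o)$. Lemma~\ref{rigid}, applied at both base points, gives
\[
\langle g(z),\xi\rangle=\langle a,\xi\rangle+\langle z,\xi\rangle\qquad(z\in T,\ \xi\in\Sigma).
\]
If $a\ne o$, taking $z=g^{-1}(o)$ and $\xi=a/|a|$ shows that $a$ lies on a line through $o$. So $a$ is on the axis, and the formula gives $g(z)=z+a$. Also $a_j=-u_{\xi_j}(e'(o))$, that is, $a=\lim(F(x')-F(x))/s$. Thus $E_x$ and $E_{x'}$ converge uniformly to the same isometry, and $|a|\le10$. This is a contradiction.

If $|xx'|/s\to\infty$, apply the same argument on scale $|xx'|$. It gives $|F(x)-F(x')|/|xx'|\to1$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stable}]
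We fix constants in this order. Put $\eps=10^{-5}$, and choose $\delta\le\eps$ for the tame family $\cB$ as in the paragraph after Lemma~\ref{patch}. Choose $\theta\le\delta/100$ so small that Lemma~\ref{near} turns $200\theta r$-approximations in $\cB$ into embeddings at distance at most $\delta r/2$. Choose $\eta$ by Lemma~\ref{cons}. Let $i$ be large.

{\em The stopping radius.} For $t\in\R^k$ and $z=(t,y)\in T$ put
\[
r(t)=\inf\{s+|F(x)-t|:(x,s)\text{ is good}\},\qquad\rho(z)=\max\{r(t),|y|\}.
\]
Both functions are $1$-Lipschitz. The tangent cone at a point of the axis is $T$, and $F$ converges to the projection to the axis. So by (\ref{good}), $r\to0$ uniformly on $\{|t|\le6\}$, and $(o_i,1)$ is good for large $i$.

Define $\Psi:B(o,5)\to X_i$ as follows. If $\rho(z)>0$, choose a good pair $(x_z,2\rho(z))$ with $|F(x_z)-t|\le2\rho(z)$, and put $\Psi(z)=E_{x_z}(z)$. If $\rho(z)=0$, choose good pairs $(x^l,s^l)$ with $s^l\to0$ and $F(x^l)\to t$, and let $\Psi(z)$ be a limit point of $E_{x^l}(z)$.

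Let $z=(t,y)\in\bar B(o,1)$, let $s>0$ satisfy $\rho(z)\le s\le4$, and let $(x,2s)$ be any good pair with $|F(x)-t|\le2s$. Such a pair exists. For $z'\in B(z,s)$ we have $\rho(z')\le2s$ and $|F(x)-F(x_{z'})|\le7s$. Lemma~\ref{cons} on scale $4s$ therefore gives
\begin{equation}\label{psi}
|\Psi(z')E_x(z')|\le4\theta s\qquad(z'\in B(z,s)).
\end{equation}
Hence $\Psi$ changes distances in $B(z,s)$ by at most $100\theta s$, and $\Psi(B(z,s))$ is $100\theta s$-dense in $B(\Psi(z),s)$. Taking $x=o_i$ shows also that $\Psi$ is $8\theta$-close to $e_{o_i}$ on $B(o,2)$.

{\em Local embeddings.} Put $\Omega=\bar B(o,1)\cap\{\rho>0\}$. We claim that there is $L$ such that, for all large $i$ and all $z\in\Omega$, the map $\Psi$ is $\delta\rho(z)$-close on $B(z,\rho(z)/2)$ to an $L$-bi-Lipschitz embedding.

If not, take counterexamples $z_i=(t_i,y_i)$ with $L\to\infty$. Put $s_i=\rho(z_i)$, and pass to a limit $(s_i^{-1}X_i,\Psi(z_i))\to(W,w_0)$. Suppose that $T_wW$ is unstable for some $w\in\bar B(w_0,0.6)$, and let $x_i'\to w$. By (\ref{good}), $(x_i',s_i/10)$ is good for almost all $i$. Take $x$ as in (\ref{psi}) for $z_i$ and $s_i$. By Lemma~\ref{cons} on scale $4s_i$, the point $x_i'=E_{x_i'}(F(x_i'))$ is $4\theta s_i$-close to $E_x(F(x_i'))$. So the point $F(x_i')$ of the axis is within $0.7s_i$ of $z_i$. Then $|y_i|\le0.7s_i$ and $r(t_i)\le0.8s_i$, contrary to $\rho(z_i)=s_i$.

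Thus all tangent cones on $\bar B(w_0,0.6)$ are stable. By Corollary~\ref{tame}, the sequence $s_i^{-1}X_i$ is trivial near this ball. By the choice of $\theta$, Lemma~\ref{near} embeds the rescaled ball $B(z_i,s_i/2)$ in $B(w_0,0.6)$, with a uniform constant and within $\delta/2$ of the map induced by $\Psi$. Composing the two embeddings gives a contradiction, and the claim is proved.

{\em The global embedding.} The constant $L$ depends on $\eta$, but the number $\delta$ in Lemma~\ref{patch} does not depend on $L$. So the local embeddings can be patched to a map $h$. Put $h=\Psi$ on $\{\rho=0\}$. Then $h$ is $2\eps\rho$-close to $\Psi$ on $\bar B(o,1)$.

Let $z,z'\in\bar B(o,1)$ be at distance $d>0$. If $d<\rho(z)/1000$, then $|h(z)h(z')|/d$ is bounded above and below by the patching. Otherwise put $s=\max\{\rho(z),2d\}\le1000d$. By (\ref{psi}), $|h(z)h(z')|$ differs from $d$ by at most $7\eps s\le d/2$. So $h$ is bi-Lipschitz with a constant independent of $i$.

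It remains to see that $h$ is open on $B(o,1)$. Let $x$ be a point near $h(z_0)$, where $|z_0|<1$, and let $h(z)$ be a point of $h(\bar B(o,1))$ nearest to $x$. Then $z$ is near $z_0$. Suppose that $d=|x\,h(z)|>0$. If $\rho(z)>0$, then $h$ is open at $z$, and there is a nearer point on a shortest path to $x$. If $\rho(z)=0$, then by (\ref{psi}) the set $h(B(z,2d))$ comes within $6\eps d$ of $x$. Both are impossible, so $x=h(z)$.

By (\ref{ball}), the image of $h$ contains $B(o_i,1/2)$. This contradicts the choice of the $X_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $x\in X\in\cM$. Any blow-up limit of $(X,x)$ is an Alexandrov space, and its tangent cone at the base point is again a blow-up limit of $(X,x)$. This cone is stable. So there is $r>0$ such that the $r$-balls about the base points of all members of $\cM$ near $(X,x)$ form a tame family. By compactness and rescaling, there is $r_0$ such that all balls of radius $\le r_0$ in members of $\cM$ form a tame family.

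Let $\Psi:X\to X'$ be a $\delta$-approximation, and put $r=C\delta$ with a large constant $C=C(n,v,Q)$. If $r\le r_0$, Lemma~\ref{near} gives uniformly bi-Lipschitz embeddings of the balls $B(x,r/2)$ close to $\Psi$. Lemma~\ref{patch} with $\rho=r$ patches them to a local homeomorphism $h$, which is $10^{-4}r$-close to $\Psi$ and uniformly bi-Lipschitz on balls of radius $r/1000$. It is injective and proper, hence a homeomorphism. It is bi-Lipschitz since $X$ and $X'$ are length spaces.
\end{proof}

\section{Proofs of Theorems 1.3 and 1.4}

\begin{proof}[Proof of Theorem~\ref{C}]
We have $r^{2p}\avg_{B(x,r)}K_-^p\le\Lambda v^{-1}r^{2p-n}$. So after a fixed rescaling Proposition~\ref{curv} b) applies, and (\ref{doub}) bounds the volumes of balls from above. The rescaled manifolds and their limits thus lie in one class $\cM(n,v',Cr^\beta)$, and Theorem~\ref{B} applies. Finiteness follows by precompactness.
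\end{proof}

\Rk 3. Theorem~\ref{A} covers a scale invariant case. Suppose that $\Ric\ge-(n-1)$, $\vol B(x,1)\ge v$, and $r^{2-n}\int_{B(x,r)}K_-\le\kappa$ for all $x$ and all $r\le r_0$. The last condition holds if $K_-$ is small in $L^{n/2}$ on $r_0$-balls. If $\kappa=\kappa(n,v,\delta)$ is small, Proposition~\ref{curv} c) and precompactness show that a fixed rescaling of $M$ lies in $\cR(n,v',\delta)$, with $v'=v'(n,v)$. So bi-H\"older stability and finiteness hold for these manifolds.

\begin{proof}[Proof of Theorem~\ref{D}]
We follow Gromov \cite{G,C}. That an approximate comparison can replace Toponogov's theorem in his argument was observed by Wei \cite{W}. By Proposition~\ref{curv} b) and Lemma~\ref{mono} with $\mu\to0$, there is $r_0(n,p)>0$ such that
\begin{equation}\label{top}
|\exp_x(u)\exp_x(w)|^2\le|u-w|^2+10^{-3}\max\{|u|,|w|\}^2
\end{equation}
for all minimizing vectors $u,w$ of length at most $2r_0$.

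A {\em chain} for $x$ is a sequence of critical points $y_1,\dots,y_k\in\bar B(x,r_0)\setminus\{x\}$ of the distance from $x$, with $|xy_{j+1}|\ge10|xy_j|$. Let $j<l$, normalize $|xy_j|=1$, and let $z$ be the point at distance $10$ on a shortest path $[xy_l]$. Since $y_j$ is critical, (\ref{top}) at $y_j$ gives $|y_jz|^2\ge98.8$. Then (\ref{top}) at $x$ shows that $[xy_j]$ and $[xy_l]$ make an angle greater than $\pi/3$. So chains have length at most $3^n$.

Let the content $\cont(x,r)$ be the rank of $H_*(B(x,r))\to H_*(B(x,5r))$. Gromov's covering lemma \cite{G,C} is purely topological. For a finite family of balls $B_a$ of equal radius, it bounds the rank of $H_*(\bigcup B_a)\to H_*(\bigcup10^{n+1}B_a)$ by the product of three numbers: $n+1$, the number of subfamilies of $\{10^nB_a\}$ with nonempty intersection, and the largest content of a ball $10^jB_a$ with $0\le j\le n$. Apply it three times, using (\ref{doub}). We get $A=A(n)$ such that for every ball $B(x,r)$ with $r\le r_0$ there are $x_1$ and $r_1$ with
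\begin{equation}\label{cov}
|xx_1|\le1.11r,\qquad r_1\le r/1000,\qquad\cont(x_1,r_1)\ge\cont(x,r)/A.
\end{equation}

Say that $B(x,r)$, $r\le r_0/3$, has class $k$ if every $x'\in B(x,2r)$ has a chain of length $k$ outside $B(x',30r)$. Suppose that some ball of class $k$ has content at least $c>1$. The radii of such balls have a positive infimum, since $M$ is closed. Choose one, $B(x,r)$, with radius less than twice the infimum, and take $B(x_1,r_1)$ from (\ref{cov}).

For $x'\in B(x_1,2r_1)$, the distance from $x'$ has a critical point at distance between $r/10$ and $3r$. Otherwise the isotopy lemma and the inclusions $B(x,r)\subset B(x',3r)\subset B(x,5r)$ would give
\[
\cont(x',r/10)=\dim H_*(B(x',3r))\ge c,
\]
while $B(x',r/10)$ has class $k$, contrary to the choice of $r$. Hence $B(x_1,r_1)$ has class $k+1$ and content at least $c/A$.

Every ball of radius $\le r_0/3$ has class $0$, and none has class greater than $3^n$. So all these balls have content at most $A^{3^n}$. Finally, cover $M$ by the balls of radius $10^{-n-1}r_0$ about a maximal net with this separation. By (\ref{doub}) there are at most $C^{1+\diam M}$ of them, and each of their $10^n$-fold enlargements meets boundedly many others. The covering lemma completes the proof.
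\end{proof}

\end{document}
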